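\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\epsilon}
\newcommand{\U}{\mathbb{U}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Sur}{\mathcal{S}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\CR}{CR}

\begin{document}
\title{On counting jumps between CLE$_4$ loops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the number of jumps of length less than $\eps$ needed to go from one loop of a CLE$_4$ to another, divided by $\log(1/\eps)$, converges almost surely as $\eps\to0$. The limit is a conformally invariant metric, for which the distance of a loop to the boundary is its time of appearance in the uniform exploration of Werner and Wu. This gives an explicit formula for the CLE$_4$ metric with wired boundary, and a direct construction of it.
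\end{abstract}

\section{Introduction}

The Conformal Loop Ensemble CLE$_4$ of \cite{Sh,SW} is a random countable family of disjoint, non-nested simple loops in a simply connected domain. Werner and Wu \cite{WW} found that these loops can be generated by a growth process, the \emph{uniform exploration}, that starts from the whole boundary at once and commutes with conformal maps without any time-change. They proposed to view the time $\tau(\gamma)$ at which a loop $\gamma$ appears as its distance to the boundary, each loop being collapsed to a point. Their construction does not say what this distance measures. They asked whether it is a function of the loops at all, and whether it extends to a distance between loops.

The times $\tau(\gamma)$ were later related to level lines of the Gaussian Free Field \cite{WaWu}, and to distances to the root in $3/2$-stable planar maps \cite{Kam}. A metric was constructed in unpublished work of Sheffield, Watson and Wu. The two questions were recently answered by Kammerer, Kavvadias, Miller and Tian in a series of three papers \cite{K1,K2,K3}. They obtain a metric as the limit in law, when $\kappa\downarrow4$, of the graph distance between the touching loops of a CLE$_\kappa$. They characterize it by axioms, and prove that it is a measurable function of the CLE$_4$. Their approximation uses other loop ensembles, and their formula for the metric takes the uniform exploration as an input. So it remains to say how one reads the distance from a given sample of the loops.

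This is what we do here. Suppose that a traveller moves for free along the loops and along the boundary, and is allowed to make jumps of Euclidean length less than $\eps$. Our main result is the following: \emph{Almost surely, for any two loops, the minimal number of jumps needed to go from one to the other, divided by $\log(1/\eps)$, converges as $\eps\to0$. The limit is a conformally invariant metric, and the distance from $\gamma$ to the boundary is $\tau(\gamma)$.} There is no multiplicative constant if time is normalized so that the loop around a given point appears at rate one.

The proof does not use \cite{K1,K2,K3}. It therefore also gives a short new answer to the two questions of \cite{WW}, with a rate of convergence. Only at the end do we use those papers, to show that the limit is their metric with the boundary collapsed to a point.

It may be surprising that a Euclidean count has a conformally invariant limit. The reason is our second result: \emph{In every simply connected domain, however rough, the loop around a given point comes within distance $\eps$ of the boundary with probability $(1+o(1))/\log(1/\eps)$, uniformly over all domains of given conformal radius.} For a smooth boundary, this is a sharp form of the logarithmic behavior of SLE$_4$ found by Schramm and Zhou \cite{SZ}, from whom we borrow the idea of integrating martingales along the boundary. (The law of the \emph{extremal} distance to the boundary is computed in \cite{ALS}.) The passage to rough boundaries rests on the estimate behind Makarov's theorem \cite{Mak} that harmonic measure has dimension one.

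The second result shows that the rescaled number of jumps from the boundary to the loop around a point is asymptotically exponential, as $\tau$ is. To see that the two variables are close, and not just close in law, we run the uniform exploration and the exploration by jumps on the same CLE$_4$. The union of the two explored sets is again a Markovian set, and each exploration advances only through its own share of the harmonic measure of this union. The shares add up to one, and this forces the correlation of the two variables to tend to one. Unions of Markovian sets are a familiar tool in uniqueness proofs for local sets of the free field, see \cite{ASW}.

\section{Background and main statements}

Throughout, $\U$ is the unit disc, $|J|$ is the length of an arc $J$, and $\CR(z,D)$ is the conformal radius of $D$ seen from $z$. Unless otherwise stated, the constants $C$ and $c$ and those in $O(\cdot)$ are universal.

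\subsection{Loop-soups and local rules}

A CLE$_4$ $\Gamma$ in a simply connected domain $D$ is the family of outer boundaries of the outermost clusters of a Brownian loop-soup $\LL$ in $D$ with central charge one \cite{SW}. We write $\gamma(z)$ for the loop that surrounds $z$. The filled loops are disjoint and their union is dense. A compact subset of $D$ meets only finitely many loops of diameter larger than any given number. We write $\Lambda_D(A,B)$ for the mean number of loops of $\LL$ that meet both $A$ and $B$. It is finite when $D$ is bounded and $\dist(A,B)>0$.

The variable $\log(\CR(z,D)/\CR(z,\gamma(z)))$ has an exponential tail \cite{SSW}. Restricting the soup to a subdomain gives the following \emph{monotonicity}: if $A\subset D$ is connected and accumulates on $\partial D$, the probability that $\gamma(z)$ meets $A$ can only decrease when $D$ is replaced by a simply connected subdomain.

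Fix $z\in D$. A \emph{local rule} is a measurable map that assigns to a configuration $\LL$ a set $U(\LL)$, either empty or a simply connected subdomain of $D$ containing $z$, which does not change when loops contained in $U(\LL)$ are added or removed. Given a non-empty $U(\LL)$, the loops of a soup that are contained in it form a soup in $U(\LL)$. This is the usual strong Markov property. Indeed, for a finite union $V$ of closed dyadic squares, the event $\{V\subset U(\LL)\}$ and the value of $U(\LL)$ on it depend only on the loops not contained in $V$, and one lets the mesh go to zero.

\subsection{Pinned loops and explorations}\label{sec:explo}

For $x\in\partial\U$, let $\mu^x$ be the infinite measure on SLE$_4$ loops in $\U$ pinned at $x$ \cite{SW,WW}. Let $\Sur$ be the event that the loop surrounds the origin. We normalize by $\mu^x(\Sur)=1$. Let $P^{y,x}$ be the law of chordal SLE$_4$ from $y$ to $x$, closed up by the short arc between these points. Then $P^{y,x}(\Sur)$ is the harmonic measure of this arc, and
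\begin{equation}\label{eq:pinned}
\mu^x=\lim_{y\to x}P^{y,x}/P^{y,x}(\Sur),
\end{equation}
weakly on loops of diameter larger than any $\rho>0$. Under all these measures, such loops have mass $O(1/\rho)$. We also recall that an SLE$_4$ from $0$ to $\infty$ in the half-plane $\HH$ meets $B(x,r)$, for $x>0$, with probability at most $Cr/x$ \cite{AK}.

Suppose that $U\subset\U$ is simply connected, contains $0$ and agrees with $\U$ near $x$. Let $\varphi_U:U\to\U$ be conformal and fix $0$. By the restriction formula of \cite{LSW}, the measure $1_{\eta\subset U}\exp(\Lambda_\U(\eta,\U\setminus U))P^{y,x}(d\eta)$ is the law of SLE$_4$ in $U$ times a constant which is at most one. We evaluate it on $\Sur$, and use (\ref{eq:pinned}) and Fatou's lemma, to get
\begin{equation}\label{eq:restr}
\mu^x\big[e^{\Lambda_\U(\eta,\U\setminus U)};\ \Sur,\ \eta\setminus\{x\}\subset U\big]\le|\varphi_U'(x)|.
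\end{equation}

We use two constructions of CLE$_4$ from pinned loops. In both, $\Omega_t$ is the unexplored domain containing the target point $z$, and $\varphi_t:\Omega_t\to\U$ is conformal with $\varphi_t(z)=0$.

\medbreak
\emph{The rooted exploration} is the symmetric SLE$(4,-2)$ aimed at $z$, parametrized by local time \cite{Sh,SW}. If $w_t\in\partial\U$ is the image of its tip, loops $\varphi_{t-}^{-1}(\eta)$ are added with intensity $\mu^{w_{t-}}(d\eta)\,dt$. The process stops at the time $\sigma$ when a loop surrounds $z$. This loop is $\gamma(z)$, and $E[\sigma]=1$. In capacity time, the process is a Loewner chain with continuous driving function that spends zero time outside the loops. At a stopping time smaller than $\sigma$, the loops in the unexplored domain form a CLE$_4$. One may therefore move the tip to another boundary point at finitely many stopping times \cite[Section 3]{WW}.

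\medbreak
\emph{The uniform exploration} \cite[Section 4]{WW} adds loops with intensity $dt\int\mu^x(d\eta)\,|dx|/2\pi$. The explorations aimed at different points are coupled so that they agree, with the same clock, until the points are separated, and are independent afterwards. This produces a CLE$_4$ $\Gamma$ with times $(\tau(\gamma),\gamma\in\Gamma)$, and their joint law is conformally invariant. The time $\tau=\tau(\gamma(z))$ is exponential with mean one. Let $\Gamma_t$ be the family of loops of $\Gamma$ that are not in $\Omega_t$. The Poissonian construction gives the following two properties.
\begin{itemize}
\item[(U1)] Given $\tau>t$ and $(\Omega_t,\Gamma_t)$, the process continues as a uniform exploration of $\Omega_t$. In particular, the loops in $\Omega_t$ form a CLE$_4$.
\item[(U2)] Given $\tau=t$, the pair $(\Omega_{t-},\Gamma_{t-})$ has the law of $(\Omega_t,\Gamma_t)$ given $\tau>t$. The other loops are the image under $\varphi_{t-}^{-1}$ of an independent \emph{pinned configuration}. This consists of a uniform point $x\in\partial\U$, a loop $\eta$ with law $\mu^x(\cdot\cap\Sur)$, and the CLE$_4$ of a soup $\LL'$ in the part of $\U$ outside $\eta$.
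\end{itemize}

\subsection{Statements}

Let $\Gamma$ be a CLE$_4$ in a bounded simply connected domain $D$. Consider the graph with vertex set $\Gamma\cup\{\partial D\}$ in which two vertices are adjacent when their Euclidean distance is less than $\eps$. Let $N_\eps$ be its graph distance.

\begin{theorem}\label{thm:boundary}
Suppose that $\Gamma$ is generated by the uniform exploration. Let $z\in D$ and $k=\log(\CR(z,D)/\eps)$. For $k\ge C$,
$$E\Big[\Big(\frac{N_\eps(\partial D,\gamma(z))}{k}-\tau(\gamma(z))\Big)^2\Big]\le Ck^{-1/3}.$$
Almost surely, $N_\eps(\partial D,\gamma)/\log(1/\eps)\to\tau(\gamma)$ for all $\gamma\in\Gamma$.
\end{theorem}

\begin{theorem}\label{thm:metric}
Almost surely, the limit
$$d_\Gamma(\gamma,\gamma')=\lim_{\eps\to0}\frac{N_\eps(\gamma,\gamma')}{\log(1/\eps)}$$
exists for all $\gamma,\gamma'\in\Gamma\cup\{\partial D\}$ and defines a metric. If $\Phi$ is a conformal map from $D$ onto a bounded domain, then almost surely $\Phi$ is an isometry from $d_\Gamma$ to $d_{\Phi(\Gamma)}$.
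\end{theorem}

The identification with the metric of \cite{K1,K2,K3} is Proposition \ref{prop:same}.

\section{Loops that come close to the boundary}

The goal of this section is the following estimate, of which we will also need the more precise form given by Lemma \ref{lem:makarov}.

\begin{proposition}\label{prop:close}
For a CLE$_4$ in any simply connected domain $D\neq\CC$, and $k=\log(\CR(z,D)/\eps)\ge C$,
$$P\big(\dist(\gamma(z),\partial D)<\eps\big)=\frac1k+O(k^{-4/3}).$$
\end{proposition}

From now on, $k$ is large and $\delta=k^{-1/3}$.

\subsection{Chordal SLE$_4$}

Let $\eta$ be an SLE$_4$ from $0$ to $\infty$ in $\HH$, with Loewner maps $g_t$ and driving function $W=2B$. Let $I=[a,b]$ with $a\ge1$ and $b=a+1$. Put
$$X_t(x)=g_t(x)-W_t,\qquad H_t=\log\frac{X_t(b)}{X_t(a)}.$$
Since $d\log X_t(x)=-2\,dB_t/X_t(x)$, the process $H$ is a positive local martingale. It tends to $0$, because $X_t(b)-X_t(a)$ decreases and $X_t(a)$ is unbounded. So its hitting time $S_h$ of a level $h\ge H_0$ satisfies
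\begin{equation}\label{eq:ruin}
P(S_h<\infty)=H_0/h.
\end{equation}
Let $T_k$ be the first time at which $\eta$ is at distance $e^{-k}$ from $I$. The next lemma says that reaching this distance is essentially the same as $H$ reaching $2k$.

\begin{lemma}\label{lem:chordal}
For $0<\beta\le1/4$,
$$P\big(T_k<\infty,\ T_k\le S_{2k(1-\beta)}\big)+P\big(S_{2k(1+\beta)}<T_k\big)\le Ca^{-1}e^{-\beta^2k/2}.$$
\end{lemma}

\begin{proof}
Put $r=e^{-k}$. For real $s,s'$ and $x\in[a,b)$, consider the usual SLE$_4(\rho)$ weight
$$M_t(x)=g_t'(x)^{s^2}g_t'(b)^{s'^2}X_t(x)^{-s}X_t(b)^{-s'}\big(X_t(b)-X_t(x)\big)^{2ss'}.$$
It satisfies $d\log M_t=2u_t\,dB_t-2u_t^2\,dt$ with $u_t=s/X_t(x)+s'/X_t(b)$. So it is a positive local martingale, and $\int_IM_t(x)dx$ is a supermartingale when it starts finite.

For the first probability, take $s=1+\beta$ and $s'=-\beta$, so that $\int_IM_0(x)dx\le C/a$. The curve comes within $2r$ of $a$ or $b$ with probability $O(r/a)$. Otherwise, if $T=T_k$ is finite, then $\eta(T)=x_0+ir$ with $[x_0-r,x_0+r]\subset I$. We claim that
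\begin{equation}\label{eq:tip}
X_T(x)\le Crg_T'(x)\qquad\text{for }|x-x_0|\le r/2.
\end{equation}
The segment $[x_0,x_0+ir]$ is a crosscut ending at the tip. The boundary of the component on its right consists of the crosscut, of $[x_0,\infty)$, and of points that $g_T$ maps to $(-\infty,W_T]$. With probability at least $c$, a Brownian motion from $y=x_0+r/4+ir/2$ goes around the tip within distance $3r/4$ and first meets the crosscut from the left. It must then have hit $\eta[0,T]$ before. Hence $\arg(g_T(y)-W_T)\ge c$, which gives $X_T(x_0)\le C|g_T(y)-g_T(x_0)|$. As $g_T$ extends univalently to $B(x_0,r)$, Koebe's distortion theorem gives (\ref{eq:tip}).

The function $g_T'(x)=\exp(-\int_0^T2X_t(x)^{-2}dt)$ increases with $x$, so $g_T'(b)\ge X_T(b)-X_T(x)$. With (\ref{eq:tip}) and $X_T(b)-X_T(x)\le X_T(b)$, this yields
$$M_T(x)\ge c\,r^{-(1+\beta)^2}\big(X_T(x)/X_T(b)\big)^{\beta(1+\beta)}\qquad\text{for }|x-x_0|\le r/2.$$
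If $H_T\le2k(1-\beta)$, it follows that
$$\int_IM_T(x)dx\ge c\exp\big(k(2\beta+\beta^2)-2k\beta(1-\beta^2)\big)\ge ce^{\beta^2k}.$$
Optional stopping bounds the first probability.

For the second one, take $s=1-\beta$ and $s'=0$. Since $\Delta_t=X_t(b)-X_t(a)$ decreases,
$$Q_t=\Delta_t^{s-s^2}\int_Ig_t'(x)^{s^2}X_t(x)^{-s}dx$$
is a supermartingale. The time $S_{\log2}$ is finite with probability $O(1/a)$. At that time $X(a)=\Delta$, so $Q\le\int_I(g'/\Delta)^{s^2}dx\le1$ by Jensen's inequality. Now let $h=2k(1+\beta)$ and suppose that $S_h<T_k$. At time $S_h$, Koebe's $1/4$ theorem gives $g'(x)\le4X(x)/r$ on $I$. Taking $X$ as the variable of integration, we find
$$Q\ge\Delta^{s-s^2}(r/4)^{1-s^2}\int_{X(a)}^{2X(a)}X^{s^2-s-1}dX\ge c\,e^{h(s-s^2)-k(1-s^2)}.$$
The exponent is $k\beta^2(1-2\beta)\ge k\beta^2/2$. We conclude by optional stopping between $S_{\log2}$ and $S_h$.
\end{proof}

\subsection{Pinned loops}

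Let $\eta$ be a loop pinned at $w$, and $J$ an arc of $\partial\U$ at positive distance from $w$. Let $m(\eta,J)$ be $2\pi$ times the harmonic measure of $J$ from $0$ in $\U\setminus\eta$. It vanishes on $\Sur$. The quantity
$$\lambda_w(J)=\int\big(|J|-m(\eta,J)\big)\,\mu^w(d\eta)$$
is the rate at which loops pinned at $w$ shorten $J$. It is additive in $J$.

\begin{lemma}\label{lem:pinned}
One has $\lambda_w(J)\le C|J|/\dist(w,J)^2$. If $|J|\ge1/k$, $\dist(w,J)\ge\delta/10$ and $|\log(1/r)-k|\le2\log k$, then
\begin{align*}
\mu^w(\dist(\eta,J)\le r)&\le Ck^{-2/3},\\
\mu^w(\dist(\eta,J)\le r,\ \Sur)&=(1+O(\delta))\frac{\lambda_w(J)}{2\pi k}+O(k^{-5/3}).
\end{align*}
\end{lemma}

\begin{proof}
Map $\U$ onto $\HH$ by $y\mapsto i(w+y)/(w-y)$. The arc $J$ becomes an interval $[a,b]$ whose length $L$ satisfies
$$|J|/2\le L\le C\min\big(|J|/\dist(w,J)^2,\ 1/\dist(w,J)\big).$$
Let $P_R$ be the law of SLE$_4$ from $-R$ to $\infty$. By (\ref{eq:pinned}), $\mu^w$ is the limit of $\pi RP_R$ as $R\to\infty$. Define $H$ as before, so that $H_0\sim L/R$.

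The angle $\theta_t=\arg(g_t(i)-W_t)$ is a martingale with limit $\pi1_\Sur$. Let $m_t$ be $2\pi$ times the harmonic measure of $[a,b]$ from $i$ at time $t$. With $v_t=-\mathrm{Im}\,(g_t(i)-W_t)^{-1}$ and $u_t=1/X_t(a)-1/X_t(b)$, Loewner's equation gives
$$d\theta_t=2v_t\,dB_t,\qquad dH_t=2u_t\,dB_t,\qquad dm_t=-4u_tv_t\,dt.$$
So $m_t+\theta_tH_t$ is a local martingale, bounded up to $S_h$. Optional stopping gives
$$\pi h\,P_R(S_h<\infty,\ \Sur)=E_R[m_0-m_\infty]+\theta_0H_0-E_R[m_{S_h}-m_\infty].$$
By (\ref{eq:ruin}), the last expectation lies in $[0,2\pi H_0/h]$. Also $R\theta_0H_0\to0$. Finally $\pi RE_R[m_0-m_\infty]\to\lambda_w(J)$. Small curves do not contribute to this limit, because for fixed $J$ a curve of diameter $\rho$ in the disc changes $m$ by $O(\rho^2)$. Therefore, as $R\to\infty$,
\begin{equation}\label{eq:level}
\pi R\,P_R(S_h<\infty,\ \Sur)=\frac{\lambda_w(J)}{\pi h}+O(L/h^2)+o(1).
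\end{equation}
The left side is at most $\pi L/h+o(1)$. Letting $h\to\infty$ gives $\lambda_w(J)\le\pi^2L$, which is the first claim.

Under the assumptions of the other claims, $L\le Ck^{1/3}$. Mapping to $\HH$ and rescaling the interval to length one changes distances near $J$ by at most a power of $k$. Apply Lemma \ref{lem:chordal} with $\beta=\delta$ and with $k\pm C\log k$ in place of $k$, and put $h^\pm=2k(1\pm2\delta)$. Outside an event of probability $C(L/R)\exp(-k^{1/3}/3)$,
$$S_{h^+}<\infty\ \Longrightarrow\ \dist(\eta,J)\le r/2,\qquad\dist(\eta,J)\le2r\ \Longrightarrow\ S_{h^-}<\infty.$$
The two claims now follow from (\ref{eq:ruin}) and (\ref{eq:level}) by letting $R\to\infty$.
\end{proof}

\subsection{CLE$_4$ in the disc}

Let $\gamma=\gamma(0)$ for a CLE$_4$ in $\U$, and let $p(k)=P(\dist(\gamma,\partial\U)<e^{-k})$.

\begin{lemma}\label{lem:disc}
For $x\in\partial\U$ and $r>0$, the loop $\gamma$ meets $B(x,r)$ with probability at most $Cr$. Moreover, $p(k)=(1+O(\delta))/k$.
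\end{lemma}

\begin{proof}
Let $I$ be a closed arc, and let $\ell=2\pi-|I|>0$. Run the rooted exploration towards $0$ and put $J_t=\varphi_t(I)$. We keep the tip away from $I$ as follows. It starts at the midpoint of $\partial\U\setminus I$, and whenever $w_t$ leaves the middle half of $\partial\U\setminus J_t$, we move it back to the midpoint of that arc. As $|J_t|$ does not increase, $\dist(w_t,J_t)\ge\ell/5$ at all times. Between two moves, either the capacity time or the oscillation of the driving function exceeds a constant depending on $\ell$. So there are finitely many moves before $\sigma$.

By Loewner's equation, $|J_t|$ is absolutely continuous in capacity time. In local time it therefore decreases only by jumps. Setting $|J_\sigma|=0$, we get from the compensation formula that
\begin{equation}\label{eq:total}
E\int_0^\sigma\lambda_{w_t}(J_t)\,dt=|I|.
\end{equation}

Let $r\le c\ell$ and $A=\{y\in\U:\dist(y,I)<r\}$. Each point of $A$ is joined to $I$ by a segment in $A$, which Brownian motion from $0$ hits with probability $O(r)$ before leaving $\U$. As long as $A\subset\Omega_t$, the image of this segment under $\varphi_t$ has hitting probability $O(r)$, hence diameter $O(r)$. So $\varphi_t(A)$ lies within some distance $C_0r$ of $J_t$, and is far from $w_t$. Call the loop added at time $t$ \emph{close} if its image under $\varphi_{t-}$ comes within $C_0r$ of $J_{t-}$. The Loewner flow swallows a point only when the point meets the driving function, and a loop that is not close neither meets nor surrounds any part of $A$. Hence $A\subset\Omega_t$ until the first close loop. In particular, if $\gamma$ meets $A$, then $\gamma$ or an earlier loop is close.

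First take $I$ of length $r$, centered at $x$. By (\ref{eq:pinned}) and the estimate of \cite{AK}, close loops occur at rate $O(r)$. Since $E[\sigma]=1$, the first claim follows.

Now take $\ell=\delta$ and $r=e^{-k}$, and let $q$ be the probability that $\gamma$ meets $A$. Let $J_t^+$ and $J_t^-$ be obtained from $J_t$ by adding or removing an arc of length $1/k$ at each end. By the first bound of Lemma \ref{lem:pinned}, $\lambda_{w_t}(J_t^\pm)=\lambda_{w_t}(J_t)+O(\delta)$. The other two bounds for $J_t^+$, together with (\ref{eq:total}), give
$$P(\gamma\text{ is close})\le\frac{1+C\delta}k,\qquad P(\text{an earlier loop is close})\le Ck^{-2/3}.$$
If an earlier loop is close, then by monotonicity the conditional probability at that time that $\gamma$ meets $A$ is at most $q$. So $q\le(1+C\delta)/k+Ck^{-2/3}q$. By rotation invariance, $q\ge p(k)|I|/2\pi$. This proves the upper bound on $p(k)$.

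For the lower bound, let $x\in J_t^-$. By reflection, $\varphi_t^{-1}$ is univalent on $B(x,1/k)$, where it omits $0$. Its derivative is therefore $O(k)$ on $B(x,1/2k)$. So $\dist(\gamma,\partial\U)<r$ as soon as $\varphi_{\sigma-}(\gamma)$ comes within $cr/k$ of $J_{\sigma-}^-$. We apply Lemma \ref{lem:pinned} when $|J_t^-|\ge1/k$, and note that $\lambda_{w_t}(J_t)=O(\delta)$ otherwise. By (\ref{eq:total}), $p(k)\ge(1-C\delta)/k$.
\end{proof}

\subsection{Other domains}

Let $U\ne\CC$ be simply connected, and let $f:\U\to U$ be conformal with $f(0)=z$. For $w\in\U$, put $j(w)=-\log(1-|w|)$. The \emph{depth} of a loop $\gamma$ in $U$ is the maximum of $j$ on $f^{-1}(\gamma)$. For a CLE$_4$ in $U$, the depth of $\gamma(z)$ exceeds $k$ with probability $p(k)$. Put $k^\pm=k\pm k^{2/3}$.

\begin{lemma}\label{lem:makarov}
Suppose that $|\log\CR(z,U)|\le\sqrt k$, and let $\gamma=\gamma(z)$ for a CLE$_4$ in $U$. Outside an event of probability $C\exp(-ck^{1/3})$,
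$$\text{depth}\ge k^+\quad\Longrightarrow\quad\dist(\gamma,\partial U)<e^{-k}\quad\Longrightarrow\quad\text{depth}>k^-.$$
\end{lemma}

\begin{proof}
Let $b(w)=\log|f'(w)/f'(0)|$. By Koebe's theorem,
$$\log\dist(f(w),\partial U)=-j(w)+b(w)+O(\sqrt k).$$
If one of the implications fails, then $f^{-1}(\gamma)$ contains a \emph{bad} point, meaning a point with $|j(w)-k|\ge k^{2/3}$ and $|b(w)|\ge|j(w)-k|/2$.

The function $\log f'$ has Bloch norm at most $6$. Makarov's moment bound \cite{Mak}, \cite[Theorem 8.9]{Pom} then says that the mean of $b^{2n}$ on the circle of radius $\rho$ is at most $n!\,(36\log(1/(1-\rho^2)))^n$. So $|b|\ge u$ on a fraction at most $C\exp(-cu^2/(j+1))$ of the circle $\{j(w)=j\}$.

For each integer $j\ge0$, cut the annulus $\{j\le j(w)<j+1\}$ into $\lceil e^j\rceil$ equal sectors. The oscillation of $b$ on each is $O(1)$. Hence at most $Ce^j\exp(-c(j-k)^2/(j+1))$ sectors contain a bad point, and none does unless $|j-k|\ge k^{2/3}-1$. By Lemma \ref{lem:disc}, $f^{-1}(\gamma)$ meets a given sector with probability $O(e^{-j})$. It remains to sum over $j$.
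\end{proof}

Since $p(k^\pm)=(1+O(\delta))/k$, Proposition \ref{prop:close} follows by scaling.

\section{The exploration by jumps}

We now prove Theorem \ref{thm:boundary}. By scaling, we assume that $\CR(z,D)=1$, so that $\eps=e^{-k}$. We write $\gamma=\gamma(z)$, $N=N_\eps(\partial D,\gamma)$ and $\tau=\tau(\gamma)$. The event $\mathcal B=\{\CR(z,\gamma)<e^{-\sqrt k}\}$ has probability $O(e^{-c\sqrt k})$.

\subsection{The Markov property}

Let $K_0=\CC\setminus D$. Given $K_m$, let $A_{m+1}$ be its open $\eps$-neighborhood, and let $K_{m+1}$ be the closure of the union of $A_{m+1}$ and of the filled loops that meet $A_{m+1}$. These sets are connected and unbounded. As the filled loops are dense, an induction shows that the loops that meet $A_m$ are exactly those at graph distance at most $m$ from $\partial D$.

For $t\ge0$ and $m\ge0$, on the event $\{\tau>t,N>m\}$, let $U_{t,m}$ be the component of $\Omega_t\setminus K_m$ that contains $z$. Otherwise, let $U_{t,m}=\emptyset$.

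Condition on $\tau>t$ and on $(\Omega_t,\Gamma_t)$. By (U1), we may generate the loops in $\Omega_t$ from a soup $\LL$ in $\Omega_t$. The construction of $K_m$ makes sense for any configuration $\LL$: at each step, we add the filled loops of $\Gamma_t$ and the filled clusters of $\LL$ that meet $A_{m+1}$. Adding or removing loops that avoid $K_m$ changes none of $K_1,\ldots,K_m$. So \emph{$U_{t,m}$ is given by a local rule in $\Omega_t$.}

Almost surely, every loop of $\LL$ that meets $U_{t,m}$ is contained in it. Otherwise, by local finiteness, this loop would meet $\overline{A_m}$ but not $A_m$, and removing it would not change $A_m$. The Palm formula excludes this, because Brownian loops that meet the closure of a fixed connected open set without entering it have measure zero. It follows that, given $(\Omega_t,\Gamma_t)$ and a non-empty $U_{t,m}$, the loop $\gamma$ is distributed as the loop around $z$ of a CLE$_4$ in $U_{t,m}$.

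\begin{lemma}\label{lem:moments}
One has $E[N^2]\le2k^2(1+C\delta)$ and $E[N]\ge k(1-C\delta)$.
\end{lemma}

\begin{proof}
On $\{N>m\}$, we have $N=m+1$ exactly when $\dist(\gamma,\partial U_{0,m})<\eps$. Since $\CR(z,U_{0,m})\le1$, Proposition \ref{prop:close} applied to the distance $\eps\CR(z,U_{0,m})$ shows that this has conditional probability at least $(1-C\delta)/k$. So $N$ is dominated by a geometric variable with this parameter. On the other hand, $\CR(z,U_{0,m})\ge\CR(z,\gamma)$ when $N>m$, so the same proposition gives
$$P(N=m+1,\ \mathcal B^c)\le\frac{1+C\delta}kP(N>m).$$
Summing over $m$ gives the second bound.
\end{proof}

\subsection{The speed of the uniform exploration}

For a simply connected $U\subset\U$ containing $0$, let $\omega(U)$ be the probability that Brownian motion from $0$ stays in $U$ until it reaches $\partial\U$. Put $\omega(\emptyset)=0$, and
$$\omega_{t,m}=\omega(\varphi_t(U_{t,m})).$$
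This is the share of the harmonic measure of $U_{t,m}$ that belongs to the uniform exploration. We will show that it bounds the rate at which this exploration finds $\gamma$.

Say that a loop $\eta$ pinned at $x$ \emph{fits in} $U$ if the following three conditions hold: the filled loop is contained in $U\cup\{x\}$; $\Lambda_\U(\eta,\U\setminus U)$ is finite; and $\U\cap\partial B(x,\rho)\subset U$ for some arbitrarily small values of $\rho$.

\begin{lemma}\label{lem:fit}
Let $U(\cdot)$ be a local rule in $\U$ for the point $0$. Let $(x,\eta,\LL')$ be a pinned configuration, and $\LL$ a soup in $\U$. Then
$$P\big(\eta\text{ fits in }U(\LL')\big)\le E\big[\omega(U(\LL))\big].$$
\end{lemma}

\begin{proof}
Let $F(\eta,U)=\exp(\Lambda_\U(\eta,\U\setminus U))$ if $\eta$ fits in $U$, and $F(\eta,U)=0$ otherwise. Fix $\eta$, and realize $\LL'$ as the set of loops of $\LL$ that lie outside $\eta$. Suppose that $\eta$ fits in $U'=U(\LL')$. With conditional probability $1/F(\eta,U')$, all the other loops of $\LL$ are contained in $U'$, and then $U(\LL)=U'$. Hence
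$$P\big(\eta\text{ fits in }U(\LL')\,\big|\,\eta\big)\le E\big[F(\eta,U(\LL))\,\big|\,\eta\big].$$
It is therefore enough to show that, for each fixed $U$,
\begin{equation}\label{eq:fixedU}
\int_{\partial\U}\mu^x[F(\eta,U);\Sur]\,\frac{|dx|}{2\pi}\le\omega(U).
\end{equation}

Every component of $\U\setminus U$ accumulates on the circle. Remove from $\U$ the closure of the union of those with diameter at least $1/n$, and let $U_n$ be the component of $0$ in what remains. These domains are simply connected and decrease to $U$. So $\omega(U_n)\downarrow\omega(U)$ and $\Lambda_\U(\eta,\U\setminus U_n)\uparrow\Lambda_\U(\eta,\U\setminus U)$. If $\eta$ fits in $U$, the third condition shows that $U_n$ agrees with $\U$ near $x$. The integral of $|\varphi_{U_n}'(x)|/2\pi$ over the points $x$ with this property is at most $\omega(U_n)$. Now (\ref{eq:fixedU}) follows from (\ref{eq:restr}) for $U_n$ and monotone convergence.
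\end{proof}

\begin{lemma}\label{lem:red}
For all $m\ge0$, $\ P(N>m+1)\le\int_0^\infty E[\omega_{t,m}]\,dt$.
\end{lemma}

\begin{proof}
Condition on $\tau=t$ and on $(\Omega_{t-},\Gamma_{t-})$, and describe the other loops by a pinned configuration, as in (U2). Put $f=\varphi_{t-}^{-1}$. Let $U(\cdot)$ be the local rule that defines $U_{t,m}$, transported to the disc. We claim that if $N>m+1$, then $\eta$ fits in $U(\LL')$.

Indeed, the filled loop $\gamma$ is then at distance at least $\eps$ from $K_m$. It has played no part in the construction of $K_m$, which is thus the set built from $\LL'$. This gives the first condition. A Brownian loop in $\Omega_{t-}$ that meets $\gamma$ and leaves $f(U(\LL'))$ must meet $K_m$. Since $D$ is bounded, this gives the second condition. By Wolff's lemma \cite[Proposition 2.2]{Pom}, there are arbitrarily small $\rho$ such that $f(\U\cap\partial B(x,\rho))$ has length less than $\eps$. These arcs meet $\gamma$, so they avoid $K_m$. This gives the third condition.

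By Lemma \ref{lem:fit}, (U1) and (U2), we get $P(N>m+1\mid\tau=t)\le E[\omega_{t,m}\mid\tau>t]$. We multiply by $e^{-t}$ and integrate.
\end{proof}

\subsection{The speed of the jumps}

The next lemma says that only the share $1-\omega_{t,m}$ is left to the jumps. Let $\mathcal B_t$ be the event that $\tau>t$ and that either $\mathcal B$ holds or $\gamma$ has depth at least $k/4$ in $\Omega_t$. This event does not depend on $m$. By (U1), Lemma \ref{lem:disc} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:error}
\int_0^\infty P(\mathcal B_t)\,dt\le E[\tau;\mathcal B]+C/k=O(1/k).
\end{equation}

\begin{lemma}\label{lem:blue}
Put $p=p(k^-)$. For all $t$ and $m$,
\begin{align*}
P(\tau>t,N=m+1)\le{}&(p+k^{-2})P(\tau>t,N>m)-pE[\omega_{t,m}]\\
&+P(\mathcal B_t,N=m+1).
\end{align*}
\end{lemma}

\begin{proof}
Condition on $(\Omega_t,\Gamma_t)$ and on a non-empty $U=U_{t,m}$. We must bound the conditional probability of $\{N=m+1\}\setminus\mathcal B_t$ by $p(1-\omega_{t,m})+k^{-2}$. We may assume that $\CR(z,U)\ge e^{-\sqrt k}$, since otherwise $\mathcal B$ holds.

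If $N=m+1$, then $\dist(\gamma,\partial U)<\eps$. By Lemma \ref{lem:makarov}, up to an event of probability $o(k^{-2})$, the depth of $\gamma$ in $U$ then exceeds $k^-$. This last event has probability $p$. Let $f:\U\to U$ be conformal with $f(0)=z$. When the depth exceeds $k^-$, choose $\xi$ uniformly among the points of $\partial\U$ for which the segment
$$s_\xi=\{u\xi:1-e^{-k^-}<u<1\}$$
meets $f^{-1}(\gamma)$. By rotation invariance of CLE$_4$, $\xi$ is uniform on $\partial\U$.

The map $\psi=\varphi_t\circ f$ is univalent from $\U$ into $\U$. Its radial limit at $\xi$ has modulus one with probability $\omega_{t,m}$. Since $\psi(\U)$ has area at most $\pi$, the Cauchy--Schwarz inequality shows that the length of $\psi(s_\xi)$ has second moment $O(e^{-k^-})$. This length therefore exceeds $e^{-k/4}$ with probability $o(k^{-2})$. If the radial limit has modulus one and the length is at most $e^{-k/4}$, then $\gamma$ has depth at least $k/4$ in $\Omega_t$, and $\mathcal B_t$ holds. The bound follows.
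\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Sum the inequality of Lemma \ref{lem:blue} over $m\ge0$ and integrate over $t$. By Lemma \ref{lem:red}, $\sum_m\int E[\omega_{t,m}]dt\ge E[N]-1$. With (\ref{eq:error}), we obtain
$$1=E[\tau]\le(p+k^{-2})E[\tau N]-p\,(E[N]-1)+O(1/k).$$
We know that $p=(1+O(\delta))/k$ and that $E[N]\ge k(1-C\delta)$. Hence $E[\tau N]/k\ge2-C\delta$. Since $E[\tau^2]=2$ and $E[N^2]/k^2\le2+C\delta$,
$$E\big[(N/k-\tau)^2\big]\le(2+C\delta)-2(2-C\delta)+2=O(\delta).$$
This bound is summable along $k=n^4$, so the convergence is almost sure along this sequence. It extends to all $k$ because $N$ is non-decreasing in $k$. Finally, every loop surrounds a point with rational coordinates.
\end{proof}

\section{The distance between two loops}

\subsection{Convergence and conformal invariance}

In this section, $k=\log(1/\eps)$. The letters $V$ and $V'$ denote Jordan domains with closure in $D$. For a loop $\gamma\subset V$, let $n_\eps^V(\gamma)$ be the graph distance from $\gamma$ to the set of vertices that are not contained in $V$, and put
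$$\tau_V(\gamma)=\liminf_{\eps\to0}n_\eps^V(\gamma)/k.$$
This is non-decreasing in $V$, and at most $\tau(\gamma)$. We will repeatedly use that multiplying $\eps$ by a constant has no effect on such limits. In particular, they are unchanged by bi-Lipschitz maps, and $\tau_V$ is conformally invariant.

\begin{lemma}\label{lem:exhaust}
Almost surely, $\sup_V\tau_V(\gamma)=\tau(\gamma)$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Fix $z$ and $V$. Remove from $V$ the filled loops that are not contained in it. On $\{\gamma(z)\subset V\}$, let $V^*$ be the component of $z$ in what remains. Given $V^*$, the loops in it form a CLE$_4$ \cite{SW}, and $n_\eps^V(\gamma(z))$ is the graph distance from $\gamma(z)$ to $\partial V^*$ for this CLE$_4$. By Theorem \ref{thm:boundary}, $\tau_V(\gamma(z))$ is the time of $\gamma(z)$ in the uniform exploration of $V^*$. Hence
$$E[\tau_V(\gamma(z));\gamma(z)\subset V]=P(\gamma(z)\subset V),$$
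which tends to $1=E[\tau(\gamma(z))]$ as $V$ increases to $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
We first show that the lower and upper limits of $N_\eps(\gamma,\gamma')/k$ are conformally invariant. If $\gamma'=\partial D$, this follows from Theorem \ref{thm:boundary} and the conformal invariance of the uniform exploration. For two loops in $V$, let $N_\eps^V$ be their distance in the subgraph of loops contained in $V$. Then
\begin{align*}
N_\eps(\gamma,\gamma')&\ge\min\big(N_\eps^V,\ n_\eps^V(\gamma)+n_\eps^V(\gamma')\big),\\
N_\eps(\gamma,\gamma')&\le\min\big(N_\eps^V,\ N_\eps(\gamma,\partial D)+N_\eps(\gamma',\partial D)\big).
\end{align*}
By Lemma \ref{lem:exhaust},
$$\limsup_{\eps\to0}\frac{N_\eps(\gamma,\gamma')}k=\min\Big(\inf_V\limsup_{\eps\to0}\frac{N_\eps^V}k,\ \tau(\gamma)+\tau(\gamma')\Big),$$
and the same holds with lower limits. The right side is conformally invariant, because a conformal map is bi-Lipschitz on $\overline V$.

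It is therefore enough to find one bounded domain $D_0\ni0$ in which, almost surely, $N_\eps(\gamma(0),\gamma')/k$ has a positive finite limit for all $\gamma'\ne\gamma(0)$. Indeed, $(D_0,0)$ can then be mapped onto $(D,z)$ for each rational $z$, and the triangle inequality passes to the limit.

We use the nested CLE$_4$ in the whole plane. Kemppainen and Werner \cite{KW} proved that its law is invariant under $\iota:y\mapsto1/y$. For each $R$, given the outermost loop around $0$ contained in $B(0,R)$, the loops of the next generation form a CLE$_4$ inside it. Every loop around $0$ is of this form for some rational $R$. So, almost surely, the last conclusion of Theorem \ref{thm:boundary} holds inside every loop around $0$, both for the ensemble and for its image under $\iota$.

Let $D_0$ be the inside of the loop given by $R=1$. Let $\Gamma$ be the next generation, and $\gamma=\gamma(0)$ its loop around $0$. The image of $\Gamma\cup\{\partial D_0\}$ under $\iota$ consists of the loop $\iota(\gamma)$ and of the next generation inside it. In this image, the graph distance from $\iota(\gamma)$ to any other vertex is a distance to the boundary. Divided by $k$, it has a positive finite limit. As $\iota$ is bi-Lipschitz on the closed annulus between $\gamma$ and $\partial D_0$, the same holds before inversion. By Fubini's theorem, almost every realization of $D_0$ has the required property.
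\end{proof}

\subsection{Identification of the metric}

We first show that $d_\Gamma$ is determined by the uniform explorations of subdomains.

\begin{lemma}\label{lem:sup}
Almost surely, for all distinct loops $\gamma$ and $\gamma'$,
\begin{equation}\label{eq:sup}
d_\Gamma(\gamma,\gamma')=\sup\big\{\tau_V(\gamma)+\tau_{V'}(\gamma'):\ \gamma\subset V,\ \gamma'\subset V',\ \overline V\cap\overline{V'}=\emptyset\big\}.
\end{equation}
\end{lemma}

\begin{proof}
A path from $\gamma$ to $\gamma'$ must leave $V$ and enter $V'$. So $N_\eps(\gamma,\gamma')\ge n_\eps^V(\gamma)+n_\eps^{V'}(\gamma')-1$, which gives one inequality.

For the other, we begin with a remark in the setting of Section 4. Let $0<u<t$ and $m=\lfloor uk\rfloor$. By Theorem \ref{thm:boundary}, $P(\tau>t,N\le m)\to0$. The law of $\CR(z,\gamma(z))/\CR(z,U_{t,m})$ given $\{\tau>t,N>m\}$ is that of $\CR(z,\gamma(z))/\CR(z,\Omega_t)$ given $\{\tau>t\}$, and the first ratio is at least the second. So $\CR(z,U_{t,m})/\CR(z,\Omega_t)\to1$ in probability on $\{\tau>t\}$, and $U_{t,m}$ contains any given compact subset of $\Omega_t$ with probability tending to one. Thus, with probability tending to one, more than $m$ jumps are needed to go from the boundary to a loop that meets this compact set.

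By conformal invariance, we may assume that $D=D_0$ and $\gamma=\gamma(0)$ as in the previous proof. We work in the inverted picture. There, $\iota(\gamma)$ is the boundary, $\gamma_1=\iota(\gamma')$ and $\gamma_2=\iota(\partial D_0)$ are two loops, and $d_\Gamma(\gamma,\gamma')=\tau(\gamma_1)$. Let $\Omega_t$ be the unexplored domain containing $\gamma_1$. Let $s>0$ be the supremum of the times at which it contains both loops, and take rationals $0<t<s<t'$.

Given $\beta>0$, there is a Jordan domain $Q'\supset\gamma_1$, whose closure lies in $\Omega_t$ and outside $\gamma_2$, such that $\tau_{Q'}(\gamma_1)\ge\tau(\gamma_1)-t'-\beta$. If $\tau(\gamma_1)\le t'$, a small neighborhood of the filled loop will do. Otherwise, we use (U1) and Lemma \ref{lem:exhaust} in $\Omega_{t'}$. Next choose a rational polygon $Q$, with closure in $\Omega_t$, that contains $\overline{Q'}$ and $\gamma_2$.

Let $V'=\iota(Q')$, and let $V$ be the image under $\iota$ of the complement of $\overline Q$ in the sphere. These domains are allowed in (\ref{eq:sup}). As $V$ belongs to a fixed countable family, the proof of Lemma \ref{lem:exhaust} shows that $\tau_V(\gamma)$ is a true limit. So the remark above gives $\tau_V(\gamma)\ge t$. The supremum in (\ref{eq:sup}) is therefore at least $d_\Gamma(\gamma,\gamma')-(t'-t)-\beta$.
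\end{proof}

Let $\dd$ be the CLE$_4$ metric of \cite{K1,K2,K3}, with our normalization of time. Let $B_t(\gamma)$ be the closure of the union of the filled loops at $\dd$-distance at most $t$ from $\gamma$. We use the following results of \cite{K2,K3}.
\begin{itemize}
\item[(i)] Any two loops are joined by a geodesic. This is a continuous path which lies on the loops, outside a set of Hausdorff dimension zero.
\item[(ii)] The map $t\mapsto B_t(\gamma)$ is right-continuous. If $B_t(\gamma)$ meets $B_u(\gamma')$, then $\dd(\gamma,\gamma')\le t+u$.
\item[(iii)] For deterministic $V$, the internal metric of $\dd$ in $V^*$ is the metric of the CLE$_4$ in $V^*$.
\item[(iv)] The times at which the balls $B_t(\gamma)$ reach the boundary have, jointly with $\Gamma$, the law of the times $\tau(\gamma)$.
\end{itemize}
The metric $\dd$ does not allow free travel along the boundary, which explains the minimum below.

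\begin{proposition}\label{prop:same}
For a CLE$_4$ in $\U$, almost surely, for all $\gamma,\gamma'\in\Gamma$,
$$d_\Gamma(\gamma,\gamma')=\min\big(\dd(\gamma,\gamma'),\ \tau(\gamma)+\tau(\gamma')\big).$$
\end{proposition}

\begin{proof}
Call the right side $d'$. We check that it satisfies (\ref{eq:sup}). By monotonicity, $V$ and $V'$ can be taken to be rational polygons there.

By Theorem \ref{thm:boundary}, the times in (iv) are almost surely equal to $\tau(\gamma)$. By (i), the balls are connected. By (i) and (iii), they coincide with the balls of the CLE$_4$ in $V^*$ until they reach $\partial V^*$. By (ii) with $u=0$, a ball contains every loop that it meets, so a ball that lies in $V$ lies in $V^*$. Hence
$$\tau_V(\gamma)=\sup\{t:B_t(\gamma)\subset V\}.$$

Suppose that $B_t(\gamma)\subset V$ and $B_u(\gamma')\subset V'$. Then $t+u\le\tau(\gamma)+\tau(\gamma')$. Also, a geodesic from $\gamma$ to $\gamma'$ visits a loop that is in neither ball, so $t+u\le\dd(\gamma,\gamma')$. The supremum in (\ref{eq:sup}) is thus at most $d'$.

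Conversely, let $s>0$ be the first time at which $B_s(\gamma)$ meets $\gamma'$, meets $\partial\U$, or separates $\gamma'$ from $\partial\U$. This time is attained, by right-continuity. Take $t<s$. Take $u<d'-s$ if $d'>s$, and $u=0$ otherwise.

If $d'>s$, then $B_u(\gamma')$ is disjoint from $B_s(\gamma)$ by (ii), and there are two cases. In the first, $B_s(\gamma)$ separates $B_u(\gamma')$ from the circle. In the second, $B_s(\gamma)$ joins $\gamma$ to the circle, and then $u<d'-\tau(\gamma)\le\tau(\gamma')$. In both cases, $B_u(\gamma')$ neither meets the circle nor surrounds $\gamma$. This is also true if $d'\le s$.

So the balls $B_t(\gamma)$ and $B_u(\gamma')$, with their holes filled, are disjoint compact subsets of $\U$. They have polygonal neighborhoods $V$ and $V'$ with disjoint closures. The supremum in (\ref{eq:sup}) is therefore at least $t+u$, and hence at least $d'$.
\end{proof}

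\section{Comments and open questions}

\subsection{A dual formula}

The time $\tau$ also measures how narrow the CLE$_4$ carpet is. Take $D=\U$. Then $N=N_\eps(\partial\U,\gamma(z))$ is exactly the largest number of continua in the carpet that separate $z$ from infinity and are at mutual distance at least $\eps$. Indeed, the sets $\partial U_{0,m}$ for $0\le m<N$ form such a family. Conversely, there is a path from $z$ to infinity that meets the carpet only along $N$ segments of length less than $\eps$, and each segment meets at most one of the continua. By Theorem \ref{thm:boundary}, the carpet therefore holds $(\tau(\gamma(z))+o(1))\log(1/\eps)$ such $\eps$-separated circuits around $z$, and no more.

\subsection{Some open questions}

\begin{enumerate}
\item Consider a lattice model of mesh $\eps$ whose loops converge to CLE$_4$, and declare two loops adjacent when they are within a bounded number of lattice steps. Does the graph distance, divided by $\log(1/\eps)$, converge to a multiple of $d_\Gamma$? Convergence of the loops is not enough, since Proposition \ref{prop:close} involves all scales down to $\eps$. The same question for $3/2$-stable maps is a conjecture of Kammerer \cite{Kam}, and is not settled here.
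\item What is the true order of $N_\eps-d_\Gamma\log(1/\eps)$? The exponent $1/3$ in Theorem \ref{thm:boundary} was chosen for convenience.
\item For $\kappa\in(8/3,4)$, the boundary exponent $8/\kappa-1$ exceeds one, and one expects $N_\eps$ to grow like a power of $1/\eps$. Does it converge, after rescaling, to a conformally covariant metric on the loops?
\end{enumerate}

\end{document}
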